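\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RH}{\RR H^4}
\newcommand{\CH}{\CC H^2}
\newcommand{\cW}{\mathcal W}
\newcommand{\Xbar}{\overline X}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rc}{\mathring{\mathrm R}}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{propintro}[theointro]{Proposition}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{rmk*}{Remark}

\title{ACH Einstein manifolds with disconnected boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

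\begin{abstract}
We construct asymptotically complex hyperbolic Einstein $4$-manifolds with
any number of ends, whose CR structure at infinity has positive Webster
curvature on every end. The bottom of their spectrum can be arbitrarily
small. Hence neither the connectedness theorem of Witten--Yau nor the
spectral theorem of Lee extends to complex hyperbolic asymptotics. The main
step is a gluing theorem which turns a real hyperbolic end into a complex
hyperbolic one.
\end{abstract}

\maketitle

\section{Introduction}

If the conformal infinity of an \emph{asymptotically real hyperbolic} (AH)
Einstein manifold has positive scalar curvature, then the manifold has only
one end, and its Laplacian has no eigenvalue below the essential spectrum. We
show that both statements are false for \emph{asymptotically complex
hyperbolic} (ACH) Einstein manifolds. To our knowledge, our examples are also
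the first ACH Einstein manifolds with more than one end, whatever the sign of
the curvature at infinity.

\subsection{Statement of results}

Throughout, $X$ is the interior of a compact connected $4$-manifold $\Xbar$
with boundary $Y$, and Einstein metrics are normalized by $\Ric=-3g$. For a
tensor $T$ and a positive function $w$, the notation $T=O(w)$ means that
$|\nabla^lT|\leq C_lw$ for every $l\geq0$.

A metric $g$ on $X$ is AH if, in a collar of $Y$ with defining function
$\rho$,
\begin{equation}\label{eq:AH}
 g=\frac{d\rho^2+\gamma}{\rho^2}+O(\rho)
\end{equation}
for some metric $\gamma$ on $Y$. Its conformal infinity is the conformal
class of $\gamma$. The metric is ACH if, in a collar $(r_0,\infty)\times Y$,
\begin{equation}\label{eq:ACH}
 g=2\,dr^2+\tfrac12e^{4r}\eta^2+\tfrac12e^{2r}d\eta(\cdot,J\cdot)
   +O(e^{-\delta r})
\end{equation}
for some $\delta>0$. Here $\eta$ is a contact form on $Y$ and $J$ is a
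complex structure on $\ker\eta$ with $d\eta(\cdot,J\cdot)>0$. The conformal
infinity is now the CR structure $J$. We call it \emph{positive} if it admits
a contact form of positive Tanaka--Webster curvature. In both settings, an
Einstein metric is \emph{unobstructed} if the linearized Einstein operator
\[
 L_g=\nabla^*\nabla-2\Rc,
\]
acting on symmetric $2$-tensors, has no $L^2$ kernel.

Suppose that an oriented AH Einstein manifold has a conformal infinity of
positive scalar curvature. By Witten--Yau \cite{WY} and Cai--Galloway
\cite{CG}, the boundary $Y$ is connected, $H_3(X,\ZZ)=0$, and
$\pi_1(Y)\to\pi_1(X)$ is onto. By Lee \cite{Lee95}, the bottom of the
spectrum is that of hyperbolic space.

For ACH metrics, there are counterparts in the K\"ahler case. A compact
connected complex surface with strictly pseudoconvex boundary has connected
boundary \cite{KR}, and Li and Wang \cite{LW} conjectured the analogue of
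Lee's theorem for K\"ahler--Einstein metrics and proved partial results. This
leaves the question whether, as in the real case, the Einstein equation and
positivity at infinity are enough. Our main theorem says that they are not.

\begin{theointro}\label{theo:main}
Let $m,N\geq1$ be integers and let $\varepsilon>0$. There is a compact
connected oriented $4$-manifold $\Xbar$, bounded by $m$ copies of the torus
$T^3$, and an unobstructed ACH Einstein metric on $X$, such that:
\begin{enumerate}
\item the conformal infinity is positive on every boundary component;
\item $X$ contains a closed connected oriented hypersurface which does not
separate it;
\item the Laplacian on functions has at least $N$ eigenvalues in
$(0,\varepsilon)$.
\end{enumerate}
\end{theointro}

Property (2) gives $H_3(X,\ZZ)\neq0$. It also shows that
$\pi_1(Y)\to\pi_1(X)$ is not onto when $m=1$. Property (3) should be compared
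with the spectrum $[2,\infty)$ of the complex hyperbolic plane, which is the
essential spectrum of an ACH metric (cf.\ \cite{EMM}).

Theorem \ref{theo:main} follows from an approximation result. Recall that
$g_0$ is \emph{smoothly conformally compact} if $\rho^2g_0$ extends to a
smooth metric on the compactification.

\begin{theointro}\label{theo:approx}
Let $(X_0,g_0)$ be an oriented, smoothly conformally compact, unobstructed
Einstein $4$-manifold. One can attach $2$-handles to $\Xbar_0$ so that each
boundary component becomes a torus and the resulting manifold $\Xbar$ has the
following property. For every compact set $K\subset X_0$, there are
unobstructed ACH Einstein metrics on $X$, with positive conformal infinity,
which are arbitrarily $C^2$-close to $g_0$ on a copy of $K$.
\end{theointro}

The handles serve only to produce tori. The change of geometry at infinity is
the following statement.

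\begin{propintro}\label{prop:convert}
Let $(X,g)$ be an unobstructed AH Einstein $4$-manifold whose boundary
components are all diffeomorphic to $T^3$. Then $g$ is a limit, in $C^2$ on
compact sets, of unobstructed ACH Einstein metrics on $X$ with positive
conformal infinity.
\end{propintro}

No assumption is made here on the conformal structures of the tori.

\begin{rmk*}
Our CR structures are not embeddable (Remark \ref{rmk:contact}), and our
metrics are not K\"ahler. We do not decide whether the theorems of
Witten--Yau and Lee hold for ACH Einstein metrics with embeddable infinity,
or in higher dimensions. In particular the conjecture of \cite{LW} is not
affected.
\end{rmk*}

\subsection{Earlier examples and method}

The ACH Einstein metrics in the literature come from the following sources.
\begin{enumerate}
\item \emph{K\"ahler--Einstein metrics}: convex cocompact quotients of the
ball, and the metrics of Cheng and Yau \cite{CY}.
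\item \emph{Metrics with symmetry}, such as the self-dual Einstein metrics
of Hitchin \cite{Hit} and of Calderbank and Singer \cite{CS}.
\item \emph{Deformations} of unobstructed metrics \cite{Biq,Mat}.
\item \emph{Additions of $1$-handles} to unobstructed metrics, by Biquard
and Rollin \cite{BR}.
\end{enumerate}
Connected manifolds of the first two kinds have connected boundary, and the
last two operations preserve this property. Real hyperbolic manifolds, on the
other hand, may have many ends, and Theorem \ref{theo:approx} applies to all
the oriented convex cocompact ones.

Our main tool is an explicit self-dual Einstein metric, a special case of the
ansatz of Calderbank and Pedersen \cite{CP}. It has a real hyperbolic cusp on
one side and an ACH end on the other, where the contact planes turn like a
helix. We insert it far out in an AH end, with a very short pitch. The
positive Webster curvature comes from the rotation of the planes, whose
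effect dies out very quickly towards the interior. A similar decay of helical
boundary data is known for AH metrics in the physics literature \cite{DGP}.

The $2$-handles are modelled on a slowly varying family of Kottler metrics.
The last member of the family is the metric used in Anderson's Dehn filling
\cite{And}, and on the boundary the construction resembles the surgery of
Ammann, Dahl and Humbert \cite{ADH}. For the linear estimate we use the
argument by contradiction of Mazzeo--Pacard \cite{MP} and Biquard--Rollin
\cite{BR}, together with a Weitzenb\"ock formula from \cite{BR}.

The models are described in Section \ref{sec:models} and the approximate
solutions in Section \ref{sec:preglue}. In Section \ref{sec:glue} we solve
the Einstein equation and prove the three statements above.

\section{Geometry of the model spaces}\label{sec:models}

We fix a smooth nonincreasing function $\chi$ on $\RR$, equal to $1$ on
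$(-\infty,1]$ and to $0$ on $[2,\infty)$. The Laplacian is
$\Delta=\nabla^*\nabla$, and $A\asymp B$ means that $A/B$ lies between two
positive constants. On the real hyperbolic space $\RH$, we denote by $x$ the
height function of the half-space model.

\subsection{Kottler metrics}\label{sec:kottler}

For $\kappa\in[-1,0]$ put
\[
 R_\kappa=\frac{1+\sqrt{1-3\kappa}}3\in\big[\tfrac23,1\big],\qquad
 \mu=R_\kappa^2(1-R_\kappa)\geq0,\qquad
 V=R^2+\kappa-\frac{2\mu}R .
\]
Then $V(R_\kappa)=0$, $V'(R_\kappa)=2$, and $V$ is increasing. Hence
\[
 q_\kappa=\frac{dR^2}V+V\,d\vartheta^2,\qquad
 R\geq R_\kappa,\quad \vartheta\in\RR/2\pi\ZZ,
\]
is a smooth complete metric on a plane. We identify all these planes with
$\CC$ by setting
\[
 R=1+|y|^2-(1-R_\kappa)\chi(|y|),\qquad \vartheta=\arg y,\qquad y\in\CC .
\]
Then $q_\kappa$ and $R$ depend smoothly on $\kappa$, and $R$ is independent
of $\kappa$ for $|y|\geq2$.

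Let $S_\kappa$ be the complete simply connected surface of curvature
$\kappa$. The \emph{Kottler metric} on $\CC\times S_\kappa$ is the warped
product
\[
 g^\kappa=q_\kappa+R^2g_{S_\kappa}.
\]
Its curvature operator is diagonal in an orthonormal frame adapted to the two
factors. The planes tangent to the factors have curvature
\[
 -\frac{V''}2=\frac{\kappa-V}{R^2}=-1+\frac{2\mu}{R^3},
\]
and the mixed planes have curvature $-V'/2R=-1-\mu/R^3$. So $g^\kappa$ is
Einstein.

In terms of the sectional curvatures $K_{ij}$ of this frame, we have
$(\Rc h)_{ii}=\sum_{j\neq i}K_{ij}h_{jj}$, and $(\Rc h)_{ij}=-K_{ij}h_{ij}$
for $i\neq j$. The eigenvalues of $\Rc$ are therefore $-3$, $1-2\mu/R^3$,
$1+\mu/R^3$ and $1+4\mu/R^3$. In particular
\begin{equation}\label{eq:P}
 2\Rc\leq P:=2+\frac{8\mu}{R^3}.
\end{equation}
For a function of $R$ one has $\Delta f=-R^{-2}(R^2Vf')'$, which gives
\begin{equation}\label{eq:barriers}
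\begin{split}
 (\Delta-P)R^{-2}&=-2\kappa R^{-4}\geq0,\\
 (\Delta-P)R^{-3/2}&=\Big(\frac14-\frac{3\kappa}{4R^2}
   -\frac{7\mu}{2R^3}\Big)R^{-3/2}.
\end{split}
\end{equation}

For $\kappa=-1$ we recover $\RH$. Indeed, take half-space coordinates
$(\rho,z,s)\in\RR_+\times\CC\times\RR$ and put
$\lambda=(\rho^2+|z|^2)^{1/2}$, $R=\lambda/\rho$, $\vartheta=\arg z$. Then
\begin{equation}\label{eq:hyp}
 g_{\mathrm{hyp}}:=\frac{d\rho^2+|dz|^2+ds^2}{\rho^2}
 =q_{-1}+R^2\,\frac{d\lambda^2+ds^2}{\lambda^2}.
\end{equation}

\subsection{The helical metric}\label{sec:helical}

Consider on $(0,\infty)$ the equation
\begin{equation}\label{eq:F}
 (\sinh r\,F')'=\tfrac34\sinh r\,F .
\end{equation}
It has a solution of the form $e^{-3r/2}$ times a convergent power series in
$e^{-2r}$ with positive constant term. (This is a multiple of the Legendre
function $Q_{1/2}(\cosh r)$.) Integrating \eqref{eq:F} from infinity shows
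that $F>0$ and $F'<0$ everywhere, and that $-\sinh r\,F'$ increases as $r$
decreases.

The origin is a regular singular point with double exponent $0$. So
$F=F_1-F_2\log r$ near the origin, where $F_1$ and $F_2$ are even and
analytic, and $F_2(0)=\lim_{r\to0}(-\sinh r\,F')>0$. We normalize $F$ by
$F_2(0)=\frac12$ and put
\[
 x=F(r),\qquad p=-2F'/F .
\]
Thus $x$ decreases from $\infty$ to $0$, and
\begin{equation}\label{eq:p}
 2p'=p^2-3-2p\coth r .
\end{equation}
We have $p>0$, and $p\to3$ at infinity. By \eqref{eq:p}, $p'<0$ wherever
$p\leq3$. It follows that $p>3$ everywhere.

On $\RR^3$, with coordinates $(y_1,y_2,\varphi)$, consider the coframe
\[
 \sigma_1=\cos\varphi\,dy_1+\sin\varphi\,dy_2,\qquad
 \sigma_2=-\sin\varphi\,dy_1+\cos\varphi\,dy_2,\qquad
 \sigma_3=d\varphi .
\]
It satisfies
\begin{equation}\label{eq:structure}
 d\sigma_1=-\sigma_2\wedge\sigma_3,\qquad
 d\sigma_2=-\sigma_3\wedge\sigma_1,\qquad d\sigma_3=0 .
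\end{equation}
The \emph{helical metric} on $\cW=(0,\infty)\times\RR^3$ is
\begin{equation}\label{eq:wall}
 g_\cW=a_0^2\,dr^2+a_1^2\sigma_1^2+a_2^2\sigma_2^2+a_3^2\sigma_3^2,
\end{equation}
where
\begin{align*}
 a_0&=\tfrac12\sqrt{p^2-1},& a_3&=\sqrt{p^2-1}\,\sinh r,\\
 a_1&=\frac{e^{r/2}}x\sqrt{\frac{p+1}{p-1}},&
 a_2&=\frac{e^{-r/2}}x\sqrt{\frac{p-1}{p+1}} .
\end{align*}

Let us describe its two ends. As $x\to\infty$, the expansion of $F$ gives
$r\asymp e^{-2x}$, and $xp\sinh r$ differs from $1$ by at most $Cxr^2$. Also
$a_0\,dr=-\sqrt{1-p^{-2}}\,dx/x$. The functions $p^{-1}$ and $xa_i-1$
($i=1,2,3$), and all their derivatives in $x$, are therefore bounded by
multiples of $xe^{-2x}$. For the hyperbolic metric, the covariant derivatives
of the unit forms $\sigma_i/x$ grow polynomially in $x$. Hence
\begin{equation}\label{eq:cusp}
 g_\cW=\frac{dx^2+\sigma_1^2+\sigma_2^2+\sigma_3^2}{x^2}+O(e^{-x})
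 \qquad(x\geq1).
\end{equation}
The first term is the metric of $\RH$.

As $r\to\infty$, we have $x\asymp e^{-3r/2}$ and, for some constant $b>0$,
\begin{equation}\label{eq:achend}
 a_0\sim\sqrt2,\qquad a_1\sim2b\,e^{2r},\qquad a_2\sim b\,e^r,\qquad
 a_3\sim\sqrt2\,e^r .
\end{equation}
Each ratio is a power series in $e^{-2r}$ with constant term $1$. If we keep
only these leading terms and replace \eqref{eq:structure} by the Heisenberg
relations $d\sigma_1=-\sigma_2\wedge\sigma_3$, $d\sigma_2=d\sigma_3=0$, then
\eqref{eq:wall} becomes the metric of the complex hyperbolic plane $\CH$,
with horospherical coordinate $r\in\RR$.

\begin{lemma}\label{lem:wall}
The metric $g_\cW$ is complete and Einstein, and one half of its Weyl tensor
vanishes.
\end{lemma}

\begin{proof}
Completeness follows from \eqref{eq:cusp} and \eqref{eq:achend}. The metric
is the one associated in \cite{CP} with the radial eigenfunction $F$ of the
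hyperbolic plane, but a direct check is short.

Put $e^0=a_0\,dr$ and $e^i=a_i\sigma_i$. The forms
$\omega_i=e^0\wedge e^i+e^j\wedge e^k$, with $(i,j,k)$ cyclic, are an
orthogonal frame of $\Lambda^+$ of constant length. Define
\[
 A_1=\frac{e^{r/2}}x,\qquad A_2=\frac{e^{-r/2}}x,\qquad
 A_3=p\sinh r+\cosh r .
\]
From $x'=-px/2$ and \eqref{eq:p} we get $A_i'=a_0a_i$. Moreover
\[
 A_2A_3-A_1=a_2a_3,\qquad A_3A_1-A_2=a_3a_1,\qquad A_1A_2=a_1a_2 .
\]
By \eqref{eq:structure}, the $1$-forms $\theta_i=A_i\sigma_i$ therefore
satisfy
\begin{equation}\label{eq:curv}
 d\theta_i+\theta_j\wedge\theta_k=\omega_i .
\end{equation}
Differentiating, we find
$d\omega_i=\theta_k\wedge\omega_j-\theta_j\wedge\omega_k$. This system
characterizes the connection forms of the Levi-Civita connection on
$\Lambda^+$ \cite{Ple}. So \eqref{eq:curv} says that the curvature operator
of $g_\cW$ acts on $\Lambda^+$ as $\pm\mathrm{Id}$. Hence $W^+$ and the
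trace-free Ricci tensor vanish, and the scalar curvature is $\pm12$. By
\eqref{eq:cusp} it is $-12$.
\end{proof}

\section{Pregluing}\label{sec:preglue}

\subsection{Weights and limits}

We shall glue twice, so we first isolate what the two constructions have in
common. For an AH metric put $\varrho=\rho$ and $H=3$. For an ACH metric put
$\varrho=e^{-r}$ and $H=4$. In both cases $\varrho$ is extended to a smooth
positive function on the whole manifold.

Let $g_j$ be a sequence of AH or ACH metrics, with errors
$E_j=\Ric(g_j)+3g_j$, and let $w_j$ be smooth positive functions. We call
$(g_j,w_j)$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] uniformly in $j$, the injectivity radius is bounded below, $w_j$
is bounded above, and the curvature and $d\log w_j$ are $O(1)$;
\item[(A2)] for each fixed $j$, we have $E_j=O(w_j)$, and
$w_j\asymp\varrho^\delta$ for some $\delta\in(0,H)$;
\item[(A3)] $\sup\,(|E_j|+|\nabla E_j|)/w_j\to0$ as $j\to\infty$.
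\end{itemize}
By (A1), for any base points $o_j$, a subsequence of
$(g_j,w_j/w_j(o_j),o_j)$ converges smoothly in the pointed sense. The limit
is a complete manifold $(X_\infty,g_\infty)$ with a positive function
$w_\infty$, and it is Einstein by (A3). We call
$(X_\infty,g_\infty,w_\infty)$ a \emph{limit} of the sequence. In listing
limits we ignore constant factors in $w_\infty$.

\subsection{Two-handles}\label{sec:handles}

Let $(X_0,g_0)$ be an oriented, smoothly conformally compact Einstein
manifold, and choose a framed link in its boundary. We describe the
construction near one component of the link; it is performed at all of them
simultaneously.

For a geodesic defining function \cite{GL} we have
$g_0=\rho^{-2}(d\rho^2+\gamma_\rho)$, and the Einstein equation gives
$\partial_\rho\gamma_\rho=0$ at $\rho=0$. Let $s\in\RR/\ell\ZZ$ be the
arclength along the knot, and let $z\in\CC$ be normal coordinates given by an
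orthonormal frame which represents the framing. Then $\gamma_0=|dz|^2+ds^2$
along the knot. We use the notation of \eqref{eq:hyp}, so that
\begin{equation}\label{eq:nearknot}
 g_0-g_{\mathrm{hyp}}=O(\lambda).
\end{equation}
Extend $\lambda$ to a smooth positive function on the complement of the link
in $\Xbar_0$, and put $R=\lambda/\rho$ on all of $X_0$. For a large integer
$j$, define
\begin{equation}\label{eq:gj1}
 g_j=g_0+\chi(e^j\lambda)(g_{\mathrm{hyp}}-g_0)
 \qquad\text{on }\{\lambda\geq e^{-j}\}.
\end{equation}

With $u=-\log\lambda$, the surface factor in \eqref{eq:hyp} is
$du^2+e^{2u}ds^2$. We close it up as follows. On $j\leq u\leq4j+1$ take the
metric
\[
 du^2+f(u)^2ds^2,\qquad f(u)=\exp\int_0^u\chi(v/2j)\,dv .
\]
It is unchanged for $u\leq2j$. For $u\geq4j$ it is a flat cylinder, of
circumference at least $\ell e^{2j}$. Fix once and for all a metric on a disk
which is cylindrical near its boundary, rescale it to this circumference, and
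attach it. We obtain a disk $(D_j,g_{D_j})$.

Define $\kappa_j:D_j\to[-1,0]$ by $\kappa_j=-\chi(u/2j)^2$, and $\kappa_j=0$
on the cap. Both $d\kappa_j$ and the difference between $\kappa_j$ and the
Gauss curvature of $D_j$ are $O(1/j)$, uniformly in $j$. We replace the
region $\{\lambda\leq e^{-j}\}$ of $X_0$ by $\CC\times D_j$, with the metric
\begin{equation}\label{eq:gj2}
 g_j=q_{\kappa_j}+R^2g_{D_j}.
\end{equation}
Here $q_{\kappa_j}$ and $R$ are those of Section \ref{sec:kottler}, with a
parameter which depends on the point of $D_j$. By \eqref{eq:hyp}, the metrics
\eqref{eq:gj1} and \eqref{eq:gj2} fit together smoothly, and so do the two
definitions of $R$.

The new manifold is the interior $X$ of the manifold obtained by attaching
$2$-handles to $\Xbar_0$ along the framed link. The metric $g_j$ is smoothly
conformally compact and AH, with defining function $1/R$. We take
\[
 w_j=R^{-7/4}.
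\]

\begin{prop}\label{prop:handles}
The sequence $(g_j,w_j)$ is admissible. Each of its limits is
$(X_0,g_0,R^{-7/4})$, or is covered by $(\RH,x^{7/4})$ or by
$(\CC\times S_\kappa,g^\kappa,R^{-7/4})$ for some $\kappa\in[-1,0]$.
\end{prop}

\begin{proof}
The surfaces $D_j$ have uniformly bounded geometry, $\kappa$ ranges over a
compact interval, and $R$ is bounded below. Together with
\eqref{eq:nearknot}, this gives (A1).

The error vanishes for $\lambda\geq2e^{-j}$. In the region
$e^{-j}\leq\lambda\leq2e^{-j}$, dilate the coordinates $(\rho,z,s)$ by $e^j$.
Then $g_j=\rho^{-2}\bar g$, where $\bar g=d\rho^2+\gamma^j_\rho$ differs from
the Euclidean metric by at most $C_le^{-j}$ in each $C^l$ norm. Since
$\lambda$ is even in $\rho$, we still have $\partial_\rho\gamma^j_\rho=0$ at
$\rho=0$. The formula for a conformal change reads
\[
 E_j=\Ric(\bar g)+\frac1\rho\Big(\partial_\rho\gamma^j_\rho
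   +\tfrac12\tr_{\bar g}(\partial_\rho\gamma^j_\rho)\,\bar g\Big).
\]
So the Euclidean $C^l$ norms of $E_j$ are at most $C_le^{-j}$. With respect
to $g_j$, this gives $E_j=O(e^{-j}R^{-2})$.

On $\CC\times D_j$, for $|y|\geq2$, we have
\[
 g_j=\frac{dR^2}{R^2}+R^2(d\vartheta^2+g_{D_j})+O(R^{-2})
\]
uniformly in $j$. The error of the leading part is the Ricci tensor of
$d\vartheta^2+g_{D_j}$. Hence $E_j=O(R^{-2})$ uniformly in $j$. On the other
hand, near any sequence of points of $\CC\times D_j$ at which $R$ is bounded
and $\kappa_j\to\kappa$, the metrics converge smoothly to $g^\kappa$. So
$E_j$ and $\nabla E_j$ tend to zero uniformly on each set $\{R\leq C\}$. As
$7/4<2$, we obtain (A2) and (A3).

Now consider base points $o_j$, and pass to a subsequence. Suppose that
$R(o_j)$ is bounded. If $o_j$ stays in a compact subset of $X_0$, the limit
is $X_0$. Otherwise $o_j$ lies in a handle or $\lambda(o_j)\to0$, and we get
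a Kottler metric by the previous paragraph or by \eqref{eq:nearknot}. Finally
suppose that $R(o_j)\to\infty$. The metrics $R^{-2}g_j$ have uniformly
bounded geometry near the boundary. Dilating them at $o_j$ by the factor
$R(o_j)$ gives in the limit a Euclidean half-space, on which $R(o_j)/R$
becomes the height $x$. So the limit is $(\RH,x^{7/4})$.
\end{proof}

\subsection{Helical ends}\label{sec:ends}

Now let $(X,g)$ be an AH Einstein manifold whose boundary components are
tori. We again work near one component, with coordinates
$(y_1,y_2,\varphi)\in(\RR/2\pi\ZZ)^3$.

Multiplying $\rho$ by a positive function on $Y$ preserves the form
\eqref{eq:AH} and changes $\gamma$ conformally. We may thus assume that
$|d\varphi|_\gamma=1$. In a collar $\{\rho\leq2\rho_0\}$ write
\[
 g=g_\gamma+\zeta,\qquad g_\gamma=\frac{d\rho^2+\gamma}{\rho^2},\qquad
 \zeta=O(\rho).
\]
Let $(d\varphi,\alpha_1,\alpha_2)$ be the $\gamma$-orthonormal coframe
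obtained from $(d\varphi,dy_1,dy_2)$ by the Gram--Schmidt process. For a
large integer $k$, put
\begin{gather*}
 \tau=k(\cos k\varphi\;\alpha_1+\sin k\varphi\;\alpha_2),\\
 \sigma_2=k(-\sin k\varphi\;\alpha_1+\cos k\varphi\;\alpha_2),\qquad
 \sigma_3=k\,d\varphi .
\end{gather*}
This is an orthonormal coframe for $k^2\gamma$. We write $O_Y(1/k)$ for any
function or form on $Y$ whose coefficients in this coframe, and their
iterated derivatives along the dual frame, are bounded by constants times
$1/k$. Since $k\,d\alpha_i=O_Y(1/k)$, the coframe $(\tau,\sigma_2,\sigma_3)$
satisfies \eqref{eq:structure} up to $O_Y(1/k)$.

In particular there is a unique function $f_k=1+O_Y(1/k)$ such that
$d(f_k\tau)=-\sigma_2\wedge\sigma_3$ on $\ker\tau$. Define $x$, $r$ and
$\sigma_1$ in the collar by
\[
 x=F(r)=k\rho,\qquad \sigma_1=\big(1+\chi(x)(f_k-1)\big)\tau .
\]
For $x\leq1$ we have $\sigma_1=f_k\tau$, and
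\begin{equation}\label{eq:almost}
\begin{split}
 d\sigma_1&=-\sigma_2\wedge\sigma_3+\sigma_1\wedge O_Y(1/k),\\
 d\sigma_2&=-\sigma_3\wedge\sigma_1+O_Y(1/k),\qquad d\sigma_3=0 .
\end{split}
\end{equation}
Let $\hat g_k$ be the metric given in the collar by formula \eqref{eq:wall},
with these forms $\sigma_i$. We set
\[
 g_k=g+\chi(\rho/\rho_0)(\hat g_k-g_\gamma)-\chi(x)\zeta,\qquad
 w_k=\rho^{1/2}.
\]
Thus $g_k=\hat g_k$ for $x\leq1$, and $g_k=g$ outside the collars.

\begin{lemma}\label{lem:positive}
For large $k$, the metric $g_k$ is ACH and its conformal infinity is
positive.
\end{lemma}

\begin{proof}
For $x\leq1$ put
\[
 \eta=-2\sqrt2\,b\,\sigma_1,\qquad \xi_1=\sqrt2\,b\,\sigma_2,\qquad
 \xi_2=2\sigma_3 .
\]
By \eqref{eq:achend},
\[
 g_k=2\,dr^2+\tfrac12e^{4r}\eta^2+\tfrac12e^{2r}(\xi_1^2+\xi_2^2)+O(e^{-2r}).
\]
By \eqref{eq:almost}, we have exactly $d\eta=\xi_1\wedge\xi_2$ on $\ker\eta$.
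So $\eta$ is a contact form, and on $\ker\eta$ we have
$\xi_1^2+\xi_2^2=d\eta(\cdot,J\cdot)$, where $J$ is the rotation by a right
angle. Changing the extension of this quadratic form from $\ker\eta$ to $TY$
changes the metric by $O(e^{-r})$. This proves \eqref{eq:ACH}.

The Webster curvature of $(J,\eta)$ is a universal polynomial in the
coefficients of $d\eta$, $d\xi_1$, $d\xi_2$ in the coframe
$(\eta,\xi_1,\xi_2)$ and in their derivatives along the dual frame. Up to
$O_Y(1/k)$, we may therefore compute it from \eqref{eq:structure}, that is,
from
\[
 d\eta=\xi_1\wedge\xi_2,\qquad d\xi_1=\tfrac14\,\xi_2\wedge\eta,\qquad
 d\xi_2=0 .
\]
With $\xi=(\xi_1+i\xi_2)/\sqrt2$, these relations become
\[
 d\eta=i\,\xi\wedge\bar\xi,\qquad
 d\xi=\xi\wedge\big(-\tfrac i8\eta\big)-\tfrac i8\,\eta\wedge\bar\xi .
\]
The Tanaka--Webster connection form is $-\frac i8\eta$, and its differential
is $\frac18\,\xi\wedge\bar\xi$. Hence the Webster curvature of $(J,\eta)$ is
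$\frac18+O_Y(1/k)$.
\end{proof}

\begin{rmk}\label{rmk:contact}
Join $\gamma$ to the standard flat metric by a path. For large $k$ the
corresponding forms $\tau$ are all contact. By Gray's theorem, $\ker\eta$ is
isotopic to the kernel of $\cos k\varphi\,dy_1+\sin k\varphi\,dy_2$. For
$k\geq2$ this contact structure is not holomorphically fillable \cite{Eli},
so $J$ is not embeddable. Exchanging $y_1$ and $y_2$ reverses the contact
orientation, which can therefore be prescribed on each end.
\end{rmk}

\subsection{Estimates for the helical ends}

\begin{prop}\label{prop:ends}
The sequence $(g_k,w_k)$ is admissible. Each of its limits is
$(X,g,\rho^{1/2})$, or is covered by one of
\begin{equation}\label{eq:three}
 (\RH,x^{1/2}),\qquad(\cW,x^{1/2}),\qquad(\CH,e^{-3r/4}).
\end{equation}
\end{prop}

\begin{proof}
All constants in this proof are independent of $k$. Let $e^0=a_0\,dr$ and
$e^i=a_i\sigma_i$ be the orthonormal coframe of $\hat g_k$. Its
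\emph{structure functions} are the coefficients of the forms $de^a$ in this
coframe. The curvature is a universal polynomial in the structure functions
and their derivatives along the dual frame. We compare them with those of
$g_\cW$ at the same value of $r$, in three regions.

\emph{The region $x\leq1$.} Here $a_1\asymp e^{2r}$ and
$a_2\asymp a_3\asymp e^r$, and the structure functions of $g_\cW$ are bounded
with all their derivatives. By \eqref{eq:almost}, the extra terms in $de^1$
have size $1/(ka_2)$ or $1/(ka_3)$. Thanks to the choice of $f_k$, there is
none in $e^2\wedge e^3$. The extra terms in $de^2$ have size $1/(ka_3)$,
$1/(ka_1)$ or $a_2/(ka_1a_3)$, and there are none in $de^0$ and $de^3$. All
these terms are $O(k^{-1}e^{-r})$. By Lemma \ref{lem:wall},
\[
 E_k=O(k^{-1}e^{-r}),\qquad\text{whereas}\qquad
 w_k=k^{-1/2}x^{1/2}\asymp k^{-1/2}e^{-3r/4}.
\]
This proves (A2), with $\delta=3/4$, and it proves (A3) in this region.

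\emph{The region $1\leq x\leq\log k$.} Now $a_i\asymp1/x$ for $i=1,2,3$. The
structure functions of $g_\cW$, and their derivatives of any given order, are
bounded by powers of $x$. Those of $\hat g_k$ differ from them by at most
$k^{-1}$ times powers of $x$. Moreover
$g_k-\hat g_k=(1-\chi(x))\zeta=O(x/k)$. Hence, for some constant $c$,
\[
 |E_k|+|\nabla E_k|\leq Ck^{-1}(\log k)^c .
\]
Since $w_k\geq k^{-1/2}$ here, this suffices for (A3).

\emph{The region $x\geq\log k$.} We have
$g_\gamma=x^{-2}(dx^2+\tau^2+\sigma_2^2+\sigma_3^2)$, and $\sigma_1=\tau$ for
$x\geq2$. The proof of \eqref{eq:cusp} therefore gives
\begin{equation}\label{eq:tail}
 g_k-g=O(e^{-x})\qquad(x\geq2).
\end{equation}
As $g$ is Einstein, $E_k=O(1/k)$ for $x\geq\log k$. Again
$w_k\geq k^{-1/2}$, and (A3) is proved.

We turn to (A1). The comparison with $g_\cW$ for bounded $x$, and
\eqref{eq:tail} for large $x$, show that the curvature and $d\log w_k$ are
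uniformly $O(1)$. They also show that $g_k$ is uniformly equivalent to $g$
for $x\geq1$. As $k\to\infty$, the manifold $Y$ with the coframe
$(f_k\tau,\sigma_2,\sigma_3)$ converges, from any base points, to $\RR^3$
with its model coframe. It is thus covered by Darboux charts of uniform size.
Over such a chart, for $x\leq1$, the metric $g_k$ is uniformly equivalent to
that of $\CH$. So the volume of unit balls is bounded below, and hence so is
the injectivity radius.

Finally take base points $o_k$ and pass to a subsequence. If $\rho(o_k)$ is
bounded below, the limit is $(X,g)$ by \eqref{eq:tail}. If $\rho(o_k)\to0$
and $x(o_k)\to\infty$, it is $\RH$, by \eqref{eq:tail} and \eqref{eq:AH}. If
$x(o_k)$ converges in $(0,\infty)$, it is $\cW$. If $x(o_k)\to0$, the
structure functions converge to those of the horospherical coframe of $\CH$,
so the limit is covered by $\CH$. In each case the limit of the weight is
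read off from $w_k=k^{-1/2}x^{1/2}$.
\end{proof}

\section{Gluing}\label{sec:glue}

\subsection{Linear theory}

We need two known results. The first is due to Biquard \cite[Ch.~I]{Biq}; see
also \cite{Lee06} for the real case and \cite[\S4.3]{BR} for the complex
case.

\begin{theo}\label{theo:fredholm}
Let $g$ be an AH or ACH metric and let $0<\delta<H$. Then
\[
 L_g:\varrho^\delta C^{2,\alpha}\longrightarrow\varrho^\delta C^{0,\alpha}
\]
is Fredholm of index zero. The kernels of $L_g$ on
$\varrho^\delta C^{2,\alpha}$ and on $\varrho^{\delta-H/2}L^2$ both coincide
with its $L^2$ kernel.
\end{theo}

The second is a Weitzenb\"ock formula of Biquard and Rollin
\cite[\S4.5]{BR}. On an oriented Einstein $4$-manifold, identify the
trace-free symmetric $2$-tensors with $\Lambda^+\otimes\Lambda^-$, and let
$d_+:\Omega^1(\Lambda^-)\to\Omega^+(\Lambda^-)$ be the self-dual part of the
exterior derivative. On these tensors,
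\[
 \tfrac12L_g=d_+d_+^*-\mathring W^--\tfrac1{12}\,\mathrm{Scal}.
\]
On multiples of the metric, $L_g$ acts as $\Delta+6$. Suppose that one half
of the Weyl tensor vanishes, and choose the orientation so that $W^-=0$.
Since $\mathrm{Scal}=-12$, we obtain
\begin{equation}\label{eq:gap}
 \int\langle L_gh,h\rangle\geq2\int|h|^2
\end{equation}
for every compactly supported $h$. In particular, conformally compact
oriented hyperbolic manifolds are unobstructed.

\subsection{Vanishing on the models}

\begin{lemma}\label{lem:vanish1}
Let $(X_\infty,w)$ be one of the three weighted manifolds \eqref{eq:three}.
If $Lh=0$ and $|h|\leq w$, then $h=0$.
\end{lemma}

\begin{proof}
Write the metric as $dt^2+\sum_{i=1}^3a_i(t)^2\sigma_i^2$ on $\RR\times G$,
where $G$ is $\RR^3$ or the Heisenberg group and $t$ increases towards the
expanding end. Fix a point $o$ with $t=0$. We first show that
\begin{equation}\label{eq:growth}
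 \int_{B(o,D)}w^2\leq CD^4e^{2D}\qquad(D\geq1).
\end{equation}

Put $v=a_1a_2a_3$. On $\RH$, and on the half $t\leq0$ of $\cW$, we have
$x\asymp e^{-t}$ and $w^2v\asymp e^{2t}$. On $\CH$, and on the half $t\geq0$
of $\cW$, the difference $t-\sqrt2\,r$ is bounded and
$w^2v\asymp e^{5r/2}\asymp e^{5t/(2\sqrt2)}$. Both exponents lie in $[1,2]$,
so in all cases
\[
 w^2v\leq Ce^{3t/2+|t|/2}.
\]

A path of length at most $D$ from $o$ to the level $t$ stays above the level
$-T$, where $T=(D-t)/2\geq0$. Above that level, $a_i\geq ce^{-T}$ on $\RH$
and on $\cW$. On $\CH$ we have instead $a_1\geq ce^{-\sqrt2T}$ and
$a_2,a_3\geq ce^{-T/\sqrt2}$. So the endpoints of these paths lie in a
Euclidean ball of radius $CDe^T$ in the first two cases, and in a Heisenberg
ball of radius $CDe^{T/\sqrt2}$ in the third. Their measure for
$\sigma_1\wedge\sigma_2\wedge\sigma_3$ is at most $CD^4e^{3T}$. Therefore
\[
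 \int_{B(o,D)}w^2\leq CD^4\int_{-D}^De^{3(D-t)/2}\,e^{3t/2+|t|/2}\,dt,
\]
which gives \eqref{eq:growth}.

All three metrics satisfy \eqref{eq:gap}; for $\cW$ this follows from Lemma
\ref{lem:wall}. Apply it to $\psi h$, where $\psi$ is a compactly supported
Lipschitz function. Since $Lh=0$, integration by parts gives
\[
 2\int\psi^2|h|^2\leq\int|d\psi|^2|h|^2 .
\]
Let $\psi=\exp\big(-\frac54\operatorname{dist}(o,\cdot)\big)$. By
\eqref{eq:growth}, $\psi h\in L^2$, so the inequality extends to this $\psi$
by cutting off. As $|d\psi|^2\leq\frac{25}{16}\psi^2$, we conclude that
$h=0$.
\end{proof}

For Kottler metrics, the $L^2$ kernel is studied in \cite{CDK}. We need a
statement about solutions which do not decay along $S_\kappa$, and we obtain
it from barriers, in the manner of \cite{GL}.

\begin{lemma}\label{lem:vanish2}
Let $(X_\infty,w)$ be $(\CC\times S_\kappa,g^\kappa,R^{-7/4})$ with
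$\kappa\in[-1,0]$, or $(\RH,x^{7/4})$. If $Lh=0$ and $|h|\leq w$, then $h=0$.
\end{lemma}

\begin{proof}
Consider first a Kottler metric. Where $h\neq0$, put $e=h/|h|$. The equation
$Lh=0$ and \eqref{eq:P} give
\begin{equation}\label{eq:kato}
 (\Delta-P)|h|=-\big(|\nabla e|^2+P-2\langle\Rc e,e\rangle\big)|h|\leq0 .
\end{equation}
The isometries of $S_\kappa$ preserve $g^\kappa$ and $R$, and act cocompactly
on each set $\{R\leq C\}$. By elliptic estimates, any sequence of translates
of $h$ has a subsequence which converges to a solution. So if a bound for
$|h|$ by a function of $R$ is asymptotically sharp along a sequence on which
$R$ is bounded, then some solution satisfies the same bound, with equality at
a point.

By \eqref{eq:barriers}, we can choose $R_*>1$ such that
$(\Delta-P)R^{-3/2}>0$ for $R\geq R_*$. Put
\[
 M=\sup_{R\leq R_*}R^2|h|,\qquad M'=\sup R^{3/2}\big(|h|-MR^{-2}\big).
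\]
Suppose that $M'>0$. Since $|h|\leq R^{-7/4}$, this supremum is approached in
a region $R_*\leq R\leq C$. After passing to a limit of translates, the
function $|h|-MR^{-2}-M'R^{-3/2}$ attains its maximum value $0$ at a point
where $R\geq R_*$. At that point $h\neq0$, and $\Delta-P$ applied to this
function is nonnegative. But it is negative by \eqref{eq:barriers} and
\eqref{eq:kato}. Hence $|h|\leq MR^{-2}$ everywhere.

Suppose now that $M>0$. Passing again to a limit of translates, we may assume
that $|h|=MR^{-2}$ at some point. Near any such point, the nonnegative
function $MR^{-2}-|h|$ is smooth, and it is superharmonic by
\eqref{eq:barriers} and \eqref{eq:kato}. By the strong maximum principle it
vanishes identically. Then $(\Delta-P)|h|\geq0$, and \eqref{eq:kato} forces
$\nabla e=0$ and $2\langle\Rc e,e\rangle=P>0$. However, by the Ricci
identity, a parallel symmetric $2$-tensor satisfies
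$\Rc e=\Ric\circ\,e=-3e$. This contradiction shows that $M=0$, so $h=0$.

On $\RH$, inequality \eqref{eq:kato} holds with $P=2$, and
$(\Delta-2)(x+x^2)=0$. The quotient $|h|/(x+x^2)$ tends to zero uniformly as
$x\to0$ and as $x\to\infty$. If $h\neq0$, then after passing to a limit of
horizontal translates this quotient attains a positive maximum. By the strong
maximum principle it is constant, which is impossible.
\end{proof}

\subsection{Perturbation to Einstein metrics}

For an admissible sequence, we use the norms
$\|h\|_{l,\alpha}=\|w_j^{-1}h\|_{C^{l,\alpha}(g_j)}$, with $\alpha\in(0,1)$
fixed.

\begin{prop}\label{prop:glue}
Let $(g_j,w_j)$ be admissible. Assume that on each of its limits, the only
solution of $Lh=0$ with $|h|\leq w_\infty$ is zero. Then for large $j$ there
is a smooth tensor $h_j=O(w_j)$, with $\|h_j\|_{2,\alpha}\to0$, such that
$g_j+h_j$ is Einstein and $L_{g_j+h_j}$ is injective on $w_jC^{2,\alpha}$.
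\end{prop}

\begin{proof}
We claim that, for large $j$ and with $C$ independent of $j$,
\begin{equation}\label{eq:uniform}
 \|h\|_{2,\alpha}\leq C\|L_{g_j}h\|_{0,\alpha}.
\end{equation}
By (A1), the Schauder estimate
\[
 \|h\|_{2,\alpha}\leq C\big(\|L_{g_j}h\|_{0,\alpha}+\sup|h|/w_j\big)
\]
holds uniformly. If the claim fails, then along a subsequence there are
tensors $h_j$ with $\sup|h_j|/w_j=1$ and $\|L_{g_j}h_j\|_{0,\alpha}\to0$.
Choose points $o_j$ at which $|h_j|\geq w_j/2$. A subsequence of
$h_j/w_j(o_j)$ converges in $C^2_{\mathrm{loc}}$, on a limit of $(g_j,w_j)$,
to a nonzero solution of $Lh=0$ with $|h|\leq w_\infty$. This contradicts the
hypothesis and proves \eqref{eq:uniform}. By (A2) and Theorem
\ref{theo:fredholm}, $L_{g_j}$ is then invertible, with uniformly bounded
inverse.

For $g=g_j$, let $\beta(h)=\delta^gh+\frac12d\tr^gh$, and consider the gauged
Einstein operator of \cite{Biq},
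\[
 \Phi(h)=\Ric(g+h)+3(g+h)+(\delta^{g+h})^*\beta(h).
\]
It expands as
\[
 \Phi(h)=E_j+\tfrac12L_{g_j}h+\tfrac12(E_j\circ h+h\circ E_j)+Q(h).
\]
By (A1), and in particular because $w_j$ is bounded above, we have for small
$h$ and $h'$
\[
 \|Q(h)-Q(h')\|_{0,\alpha}\leq
 C\big(\|h\|_{2,\alpha}+\|h'\|_{2,\alpha}\big)\|h-h'\|_{2,\alpha}.
\]
By (A3), $\|E_j\|_{0,\alpha}\to0$. The contraction principle gives a zero
$h_j$ of $\Phi$ with $\|h_j\|_{2,\alpha}\leq C\|E_j\|_{0,\alpha}$. By
elliptic regularity and (A2), it is smooth and $h_j=O(w_j)$.

The Bianchi identity for $g_j+h_j$ gives
$(\nabla^*\nabla-\Ric)\beta(h_j)=0$. The Ricci curvature of this metric is
negative for large $j$, and $\beta(h_j)$ tends to zero at infinity. So
$\beta(h_j)=0$ by the maximum principle, and $g_j+h_j$ is Einstein. Lastly,
the norm of $L_{g_j+h_j}-L_{g_j}$ between our weighted spaces tends to zero,
so injectivity follows from \eqref{eq:uniform}.
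\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convert}]
Take the sequence $(g_k,w_k)$ of Section \ref{sec:ends}. Its limits are
listed in Proposition \ref{prop:ends}. On $(X,g,\rho^{1/2})$, the hypothesis
of Proposition \ref{prop:glue} holds by Theorem \ref{theo:fredholm}, since
$g$ is unobstructed. On the other limits it holds by Lemma \ref{lem:vanish1},
applied to the lift of the solution.

We obtain Einstein metrics $g_k+h_k$ with $h_k=O(e^{-3r/4})$ for each $k$.
They are ACH, with the same conformal infinity as $g_k$, which is positive by
Lemma \ref{lem:positive}. They are unobstructed by Theorem
\ref{theo:fredholm}. They converge to $g$ in $C^2$ on compact sets, by
\eqref{eq:tail} and because $\|h_k\|_{2,\alpha}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:approx}]
Any two closed connected oriented $3$-manifolds are related by surgery on a
framed link \cite{Lic}. In each boundary component of $\Xbar_0$, choose a
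framed link whose surgery gives $T^3$. Let $(g_j,w_j)$ be the corresponding
sequence of Section \ref{sec:handles}.

We check the hypothesis of Proposition \ref{prop:glue} on the limits listed
in Proposition \ref{prop:handles}. Lemma \ref{lem:vanish2} covers all of them
except $X_0$. So let $L_{g_0}h=0$ on $X_0$, with $|h|\leq R^{-7/4}$. By
\eqref{eq:hyp} and \eqref{eq:nearknot}, the volume form near the link is
comparable to $R^2\lambda^{-2}\,dR\,d\vartheta\,d\lambda\,ds$. Since
$\rho=\lambda/R$, the integral of $\rho^2|h|^2$ there is at most
\[
 C\int R^{-7/2}\,dR\,d\vartheta\,d\lambda\,ds<\infty .
\]
Away from the link, $|h|\leq C\rho^{7/4}$. Hence $h\in\rho^{-1}L^2$. By
Theorem \ref{theo:fredholm} with $\delta=1/2$, the tensor $h$ is in $L^2$,
and it vanishes because $g_0$ is unobstructed.

We thus obtain unobstructed AH Einstein metrics $g_j+h_j$ on $X$. For large
$j$, the set $K$ lies in the region where $g_j=g_0$, and $h_j$ is as small as
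we wish in $C^2$. Fix such a $j$ and apply Proposition \ref{prop:convert} to
$g_j+h_j$.
\end{proof}

\subsection{Ends and small eigenvalues}

It remains to choose the hyperbolic manifold to which Theorem
\ref{theo:approx} is applied.

\begin{proof}[Proof of Theorem \ref{theo:main}]
We may assume that $\varepsilon<2$. By Millson \cite{Mil}, some closed
oriented hyperbolic $4$-manifold contains a connected, oriented, totally
geodesic hypersurface $\Sigma$ which does not separate it. Cut along
$\Sigma$, and glue $q$ copies of the result in a chain. To each of the two
free boundary components attach a funnel
$([0,\infty)\times\Sigma,\;dt^2+\cosh^2t\;g_\Sigma)$. This gives a convex
cocompact hyperbolic manifold $Z_q$ with two ends.

The chain is part of an infinite cyclic cover. That cover carries a smooth
function $\phi$, with bounded gradient, which increases by $1$ under the deck
transformation. Composing $\phi$ with bump functions of width comparable to
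$q/N$, we obtain $N$ functions with disjoint compact supports in the chain,
whose Rayleigh quotients are at most $CN^2/q^2$. Choose $q$ so large that
they are less than $\varepsilon/2$.

Take $m$ copies of $Z_q$, indexed by $\ZZ/m\ZZ$. Join the second end of each
copy to the first end of the next by Klein combination: remove a small
half-space from each of the two funnels, and identify the bounding
hyperplanes by an isometry compatible with the orientations. The result $X_0$
is a connected oriented convex cocompact hyperbolic manifold with $m$ ends.
It is smoothly conformally compact, and unobstructed by \eqref{eq:gap}. A
copy of $\Sigma$ inside one of the chains does not separate $X_0$, because a
loop going once around the cycle crosses it exactly once.

Apply Theorem \ref{theo:approx} to $X_0$, with a compact set $K$ containing
the supports of the $N$ test functions. We get an unobstructed ACH Einstein
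manifold $X$, bounded by $m$ tori, which satisfies (1). Property (2) is
preserved when handles are attached. If the new metric is close enough to
$g_0$ on $K$, the Rayleigh quotients stay below $\varepsilon$. The essential
spectrum is $[2,\infty)$, so the min-max principle gives $N$ eigenvalues
below $\varepsilon$. They are positive because $X$ has infinite volume. This
proves (3).
\end{proof}

\end{document}
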